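\documentclass[12pt]{amsart}
\usepackage{amsmath}
\usepackage{amssymb}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lemm}[prop]{Lemma}
\newtheorem{coro}[prop]{Corollary}

\theoremstyle{definition}
\newtheorem{defi}[prop]{Definition}
\newtheorem{rema}[prop]{Remark}
\newtheorem{exam}[prop]{Example}

\def\ra{\rightarrow}
\def\dra{\dashrightarrow}
\def\bA{{\mathbb A}}
\def\bP{{\mathbb P}}
\def\bL{{\mathbb L}}
\def\bZ{{\mathbb Z}}
\def\cB{{\mathcal B}}
\def\cI{{\mathcal I}}
\def\cO{{\mathcal O}}
\def\cU{{\mathcal U}}
\def\cX{{\mathcal X}}
\def\fo{{\mathfrak o}}
\def\fm{{\mathfrak m}}
\def\Burn{\mathrm{Burn}}
\def\Spec{\mathrm{Spec}}
\def\Hom{\mathrm{Hom}}
\def\Pic{\mathrm{Pic}}
\def\Br{\mathrm{Br}}
\def\ord{\mathrm{ord}}
\def\ind{\mathrm{ind}}
\def\ini{\mathrm{in}}
\def\codim{\mathrm{codim}}
\def\trdeg{\mathrm{trdeg}}

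\title[Specialization without resolution]{Specialization of birational types without resolution of singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\section{Introduction}

Kontsevich and Tschinkel \cite{KT}, building on work of Larsen--Lunts \cite{LL} and Nicaise--Shinder \cite{NS}, proved that birational types specialize in smooth proper families in characteristic zero. Their proof rests on resolution of singularities and weak factorization, and says nothing about reduction modulo $p$. We give an argument that uses neither tool beyond dimension two, and obtain the following:

\begin{theo}
\label{theo:main}
Let $B$ be a connected Dedekind scheme of arbitrary, possibly mixed, characteristic. Let
$$
\pi:\cX\ra B\quad\text{and}\quad \pi':\cX'\ra B
$$
be smooth and proper of relative dimension $n$, with geometrically connected fibers, and with birational generic fibers. Let $b\in B$ be a closed point with residue field $k$. Then $\cX_b$ and $\cX'_b$ are birational over $k$ in each of the following cases:
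\begin{enumerate}
\item $n$ is arbitrary, and $\cX_b$ is not $k$-birational to a product $Y\times\bP^2$;
\item $n\le 3$;
\item $n=4$ and $k$ is algebraically closed;
\item $n=4$, $k$ is perfect, and $\cX_b$ is not geometrically rational.
\end{enumerate}
Moreover, if $n=4$, the field $k$ is finite or algebraically closed, and the generic fiber of $\pi$ is rational, then $\cX_b$ is rational over $k$.
\end{theo}

There is no restriction on the characteristic of $k$. For example, a rational fourfold over a number field has rational reduction at every place of good reduction.

In arbitrary characteristic, the conclusion was known when $\cX_b$ is not ruled, by Matsusaka and Mumford \cite{MM}; case (1) replaces $\bP^1$ by $\bP^2$ in their hypothesis. Specialization of rationality for separably rationally connected threefolds over algebraically closed fields is due to de Fernex and Fusi \cite{dFF}. Very recently, resolution of singularities has been announced in characteristic large compared with the dimension \cite{PS}. An anonymous formalization project announces resolution, principalization and weak factorization over all perfect fields, and resolution statements in mixed characteristic; see the accounts in \cite[Remark 2]{PS} and \cite{Zh}. Wherever these tools are available for models of the family, the argument of \cite{KT} applies. Nothing below depends on these announcements.

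In \cite{KT}, a regular proper model $\cX$ whose special fiber has simple normal crossings is assigned a class $\rho(\cX)$ in the free abelian group $\Burn(k)$ on birational types. Our main technical result, Theorem~\ref{theo:rho}, is that over every discrete valuation ring, and in every dimension, the image of $\rho(\cX)$ in
$$
\Burn(k)/\bL^2\Burn(k)
$$
depends only on the function field of the generic fiber. Here $\bL$ is the product with the affine line. We do not construct a regular proper model dominating two given ones. Instead, we blow up one of them at finitely many generic points, discarding the loci where the centers are singular. Properness is lost, and only an inequality survives; by symmetry, this is enough.

One would like to have Theorem~\ref{theo:main} with no restrictions at all. We do not prove this. In particular, the case where $n\ge 5$ and both fibers are birational to products with $\bP^2$ is not settled here. For the general statement we have a conditional result, Theorem~\ref{theo:cond}: it follows from principalization of ideals in dimension $\le n+1$, with no functoriality assumption and no factorization theorem.

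Section~\ref{sect:burn} contains preliminaries on valuations. In Section~\ref{sect:spec} we prove the invariance of $\rho$ modulo $\bL^2$ and deduce case (1). Section~\ref{sect:four} treats threefolds and fourfolds, and Section~\ref{sect:cond} the conditional result.

\section{Burnside groups and prime divisors}
\label{sect:burn}

Let $k$ be any field. A \emph{function field} over $k$ is a finitely generated extension, not necessarily separable. The following is adapted from \cite{KT}; we will not need the ring structure.

\begin{defi}
The group $\Burn(k)$ is the free abelian group on $k$-isomorphism classes $[L]$ of function fields over $k$. It carries the endomorphism $\bL:[L]\mapsto[L(y)]$. A function field is \emph{$\bA^r$-divisible} if it is $k$-isomorphic to $M(y_1,\ldots,y_r)$ for a function field $M/k$, and \emph{ruled} if it is $\bA^1$-divisible.
\end{defi}

For a reduced $k$-scheme $Z$ of finite type, $[Z]$ is the sum of the classes of the function fields of its components. The quotient $\Burn(k)/\bL^2\Burn(k)$ is free on the classes that are not $\bA^2$-divisible. Residue fields of points, local rings and valuations are denoted by $\kappa(\cdot)$. We use the same letter for a discrete valuation ring and its normalized valuation.

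Let $O$ be a regular local ring of dimension $d\ge 2$. A \emph{quadratic transform} of $O$ is the local ring of the blowup of its maximal ideal at a point, closed or not, of the exceptional divisor $\bP^{d-1}_{\kappa(O)}$. A \emph{prime divisor of $O$} is a discrete valuation ring $V$ with the same fraction field, dominating $O$, with $\trdeg(\kappa(V)/\kappa(O))=d-1$. We rely on a classical theorem of Zariski and Abhyankar.

\begin{theo}[{\cite[Proposition 3]{Ab}}]
\label{theo:ZA}
Let $V$ be a prime divisor of $O$. The sequence of successive quadratic transforms of $O$ dominated by $V$ is finite:
$$
O=O_0\subset O_1\subset\cdots\subset O_r\subset O_{r+1}=V,\qquad \dim(O_r)\ge 2.
$$
Thus $V$ is the order valuation of $O_r$, and $\kappa(V)$ is the function field of a projective space of dimension $\dim(O_r)-1$ over $\kappa(O_r)$.
\end{theo}

A \emph{prime divisor of a function field} $L/k$ is a discrete valuation of $L$, trivial on $k$, whose residue field has transcendence degree $\trdeg(L/k)-1$.

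\begin{lemm}
\label{lemm:nonruled}
Let $M/k$ be a function field, let $c\ge 1$, and let $\nu$ be a prime divisor of $M(\bP^c)/k$ such that $\kappa(\nu)$ is not ruled. Then $\nu$ is trivial on $M$, and is the order along a hypersurface of $\bP^c_M$.
\end{lemm}

\begin{proof}
Let $A$ be the valuation ring of $\nu|_M$. We have $\trdeg(\kappa(\nu)/\kappa(A))\le c$, so either $A=M$ or $A$ is a prime divisor of $M/k$. Let $z$ be the center of $\nu$ on the regular scheme $\bP^c_A$. It lies in the closed fiber, and
$$
\dim(\cO_z)+\trdeg(\kappa(z)/k)=\trdeg(M/k)+c.
$$
If $\dim(\cO_z)\ge 2$, then $\nu$ is a prime divisor of $\cO_z$, and $\kappa(\nu)$ is ruled by Theorem~\ref{theo:ZA}. Hence $\dim(\cO_z)=1$. If $A\ne M$, then $z$ is the generic point of $\bP^c_{\kappa(A)}$, and $\kappa(\nu)$ is again ruled.
\end{proof}

The next lemma is standard.

\begin{lemm}
\label{lemm:mono}
Let $(O,\fm)$ be a regular local ring of dimension two, with regular parameters $x_1,x_2$ and fraction field $F$.
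\begin{enumerate}
\item Every $f\in O$ is a finite sum $\sum u_\alpha x^\alpha$ of distinct monomials with unit coefficients.
\item Let $f_1,\ldots,f_s\in F^\times$. After finitely many blowups of crossing points of the total transform of $x_1x_2=0$, the following holds at every crossing point: each $f_i$ or its inverse is a unit times a monomial in the equations of the two branches.
\end{enumerate}
\end{lemm}

\begin{proof}
Choose successively $v_\alpha\in O^\times\cup\{0\}$ with $f\equiv\sum_{|\alpha|<N}v_\alpha x^\alpha$ modulo $\fm^N$, for all $N$. Let $A$ be the finite set of minimal exponents with $v_\alpha\ne0$, and $\mathfrak a$ the ideal generated by the corresponding monomials. Then $f-\sum_{\alpha\in A}v_\alpha x^\alpha$ lies in $\bigcap_N(\fm\mathfrak a+\fm^N)=\fm\mathfrak a$. This gives (1).

For (2), write each $f_i$ as a fraction and expand numerator and denominator as in (1). Blowups of crossing points correspond to star subdivisions of the quadrant, and any finite set of rational rays appears after finitely many of them. We can therefore arrange that, at each crossing point, the finitely many monomials in these expansions are totally ordered by divisibility. The quotient of two distinct monomials is not a unit there, and (2) follows.
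\end{proof}

\section{Specialization}
\label{sect:spec}

Let $\fo$ be any discrete valuation ring, with uniformizer $t$, fraction field $K$ and residue field $k$. Fix a function field $F/K$ of transcendence degree $n$.

An \emph{snc model} of $F$ is a regular, integral, separated $\fo$-scheme $\cX$ of finite type with function field $F$, whose reduced special fiber is a simple normal crossings divisor $\bigcup_{i\in I}D_i$. Its strata $D_J=\bigcap_{j\in J}D_j$ are regular, but need not be smooth over $k$. We do not assume that $\cX$ is proper. As in \cite{KT}, put
\begin{equation}
\label{eqn:rho}
\rho(\cX):=\sum_{\emptyset\ne J\subseteq I}(-1)^{\#J-1}\bL^{\#J-1}[D_J]\in\Burn(k).
\end{equation}

\begin{theo}
\label{theo:rho}
If $\cX$ and $\cX'$ are proper snc models of $F$, then
$$
\rho(\cX)\equiv\rho(\cX')\pmod{\bL^2\Burn(k)}.
$$
\end{theo}

A \emph{vertex} of $\cX$ is the local ring $V\subset F$ at the generic point of some $D_i$; its \emph{type} is $[\kappa(V)]$. An \emph{edge} is a generic point $e$ of some $D_i\cap D_j$, $i\ne j$; its type is $\bL[\kappa(e)]$.

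Fix a birational type $\beta$ that is not $\bA^2$-divisible. Let $v_\beta(\cX)$ and $e_\beta(\cX)$ be the numbers of vertices and edges of type $\beta$. The coefficient of $\beta$ in \eqref{eqn:rho} is
$$
\chi_\beta(\cX):=v_\beta(\cX)-e_\beta(\cX).
$$
Theorem~\ref{theo:rho} follows from two applications of:

\begin{prop}
\label{prop:ineq}
Let $\cX$ be a proper snc model of $F$, and $\cX'$ an snc model of $F$ on which every vertex of $\cX$ has a center. Then
$$
\chi_\beta(\cX)\le\chi_\beta(\cX').
$$
\end{prop}

The proof requires some preparation. Let $V$ be a vertex of some snc model. By the dimension formula, $\trdeg(\kappa(V)/k)=n$. If the center $x$ of $V$ on another snc model has codimension $\ge2$, then $V$ is a prime divisor of $\cO_x$, so Theorem~\ref{theo:ZA} applies.

Let $\cU$ be an snc model, $z$ a point of its special fiber of codimension $d\ge2$ in $\cU$, and $Z$ the closure of $z$. Remove from $\cU$ the singular locus of $Z$, and the intersections of $Z$ with those components of the special fiber that do not contain $z$. What remains of $Z$ is regular and has normal crossings with the special fiber. Blowing it up gives an snc model, which we call the \emph{partial blowup} of $\cU$ at $z$.

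\begin{lemm}
\label{lemm:partial}
A partial blowup does not change $\chi_\beta$.
\end{lemm}

\begin{proof}
The removed set has codimension $\ge3$, so no vertex or edge is lost in removing it. Suppose that $z$ lies on $s\ge1$ components. The blowup creates one vertex and $s$ edges, all of type $\bL^{d-1}[\kappa(z)]$. If $d\ge3$, this type is $\bA^2$-divisible, and all old edges persist. If $d=2$, then $s\le2$, and exactly $s-1$ old edges, of the same type, disappear.
\end{proof}

A \emph{flag} at a vertex $V$ is a prime divisor $\nu$ of $\kappa(V)/k$. Composing $V$ with $\nu$ gives a valuation of $F$ of rank two, whose center we call the center of the flag. The \emph{slope} of $f\in F^\times$ along the flag is
\begin{equation}
\label{eqn:slope}
\sigma(f):=\nu\Bigl(\,\overline{f^{V(t)}\,t^{-V(f)}}\,\Bigr),
\end{equation}
where the bar denotes the residue in $\kappa(V)$. This is a homomorphism $F^\times\ra\bZ$. It vanishes on $t$ and on the units of the rank two valuation ring.

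\begin{defi}
\label{defi:desc}
Let $\cX$ be a proper snc model, and consider a flag with center $x\in\cX$. It is \emph{descending} if $\sigma(f)<0$ for some nonzero $f\in\cO_{\cX,x}$. It is \emph{toroidal} if $\sigma(x_i)\ne0$ for a local equation $x_i$ of some component of the special fiber through $x$.
\end{defi}

A toroidal flag is descending, because $t$ is a unit times a product of positive powers of the $x_i$. The key observation is that descending flags with nonruled residue field are scarce.

\begin{lemm}
\label{lemm:key}
Let $\cX$ be a proper snc model, and $V$ a vertex of some snc model of $F$. Consider the descending flags $\nu$ at $V$ for which $\kappa(\nu)$ is not ruled.
\begin{itemize}
\item[(a)] If $V$ is a vertex of $\cX$, each of them is toroidal and is given by an edge of $\cX$ lying on the corresponding component.
\item[(b)] Otherwise, each of them satisfies $[\kappa(V)]=\bL[\kappa(\nu)]$. There are at most two of them, and if there are two, both are toroidal.
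\end{itemize}
\end{lemm}

\begin{proof}
For (a), let $D_1$ be the component corresponding to $V$, and $x\in D_1$ the center of $\nu$. Since $D_1$ is regular and $\kappa(\nu)$ is not ruled, $x$ has codimension one in $D_1$, by Theorem~\ref{theo:ZA}. Suppose that $x$ lies on no other component. Then $t$ is a unit times $x_1^{V(t)}$, so $f^{V(t)}t^{-V(f)}\in\cO_{\cX,x}$ for all nonzero $f\in\cO_{\cX,x}$, and the flag is not descending. Hence $x$ lies on a second component $x_2=0$, and $\sigma(x_2)=V(t)\ne0$.

For (b), let $O_0\subset\cdots\subset O_r\subset V$ be the sequence of Theorem~\ref{theo:ZA}, starting from the center of $V$ on $\cX$. In each $O_j$, the element $t$ is a unit times a monomial in a regular system of parameters. Put $M=\kappa(O_r)$ and $d=\dim(O_r)$. By Lemma~\ref{lemm:nonruled}, $\nu=\ord_P$ for an irreducible form $P$ in the graded ring of $O_r$. In particular, the rank two valuation ring dominates $O_r$, so $O_0$ is the local ring of $\cX$ at the center of the flag. For nonzero $f\in O_r$, with initial form $\ini(f)$, we have
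\begin{equation}
\label{eqn:initial}
\sigma(f)=V(t)\,\ord_P(\ini(f))-V(f)\,\ord_P(\ini(t)).
\end{equation}
As the flag is descending, $P$ divides the monomial $\ini(t)$. Thus $P$ is linear and $\kappa(\nu)=M(\bP^{d-2})$. This field is not ruled, so $d=2$, $\kappa(\nu)=M$ and $\kappa(V)\simeq M(y)$. There are at most two choices of $P$.

Assume now that there are two such flags. Call $O_j$ a \emph{corner} if it has dimension two and $t=0$ has two branches in it. Then $O_r$ is a corner.

Suppose that $O_j$ is a corner with residue field $M$, and $j\ge1$. Its branches are the exceptional divisor of $O_{j-1}$ and the strict transform of a branch of $t=0$ in $O_{j-1}$. Hence $M$ is the function field of a hyperplane in that exceptional divisor. Since $M$ is not ruled, $\dim(O_{j-1})=2$ and $\kappa(O_{j-1})=M$. Going backwards, we find an index $j$ such that $\dim(O_j)=2$, all of $O_{j+1},\ldots,O_r$ are corners, and either
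\begin{itemize}
\item $O_j$ is not a corner, or
\item $j=0$ and $O_0$ is a corner.
\end{itemize}

Choose regular parameters $x_1,x_2$ of $O_j$ in which $t$ is a unit times a monomial. Each later ring is obtained by passing to a crossing point. The branches of $O_r$ therefore have equations $y_1,y_2$ which form a basis of the group $\Lambda$ of Laurent monomials in $x_1,x_2$. Write $t=u\,y_1^{m_1}y_2^{m_2}$, with $u$ a unit. By \eqref{eqn:initial}, the slopes of the two flags satisfy
$$
\sigma_1(y_1^ay_2^b)=m_2a-m_1b=-\sigma_2(y_1^ay_2^b).
$$
Each of the two rank two valuations is injective on $\Lambda$. By Lemma~\ref{lemm:mono}(1), every nonzero $f\in O_j$ is then a unit of this valuation ring times $x_1^{\alpha_1}x_2^{\alpha_2}$, for some $\alpha_1,\alpha_2\ge0$, and
$$
\sigma_i(f)=\alpha_1\sigma_i(x_1)+\alpha_2\sigma_i(x_2).
$$

If $O_j$ is not a corner, we may assume that $t$ is a unit times a power of $x_1$. Then $\sigma_i(x_1)=0$ for both $i$, and $\sigma_i(x_2)\ge0$ for one of them. That slope is nonnegative on $O_j\supseteq O_0$, although the flag is descending, a contradiction. Hence $j=0$ and $O_0$ is a corner, with branches $x_1,x_2$. Neither slope vanishes on $\Lambda$, so both flags are toroidal.
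\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:ineq}]
We modify $\cU:=\cX'$ by partial blowups, which do not change $\chi_\beta$, and then count.

\medskip
\noindent\emph{Step 1. We may assume that every vertex of $\cX$ is a vertex of $\cU$.}

Among the centers on $\cU$ of the vertices of $\cX$, choose a point $z$ of maximal codimension. If this codimension is $\ge2$, perform the partial blowup at $z$. No center is a proper specialization of $z$, so none is removed. The local rings at centers different from $z$ are unchanged. For the vertices centered at $z$, we advance one step in the sequence of Theorem~\ref{theo:ZA}. The process therefore terminates.

\medskip
\noindent\emph{Step 2. Subdividing the edges.}

An edge $e$ of $\cU$ determines a flag at each of the two vertices through it, with residue field $\kappa(e)$. Let $y_1,y_2$ be equations of the branches, and $t=u\,y_1^{m_1}y_2^{m_2}$ in $\cO_{\cU,e}$. If $f$ is a unit times $y_1^ay_2^b$, its slopes along these flags are
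\begin{equation}
\label{eqn:opp}
m_1b-m_2a\quad\text{and}\quad m_2a-m_1b.
\end{equation}
We claim that, after partial blowups at edges, every edge has the following properties with respect to $\cX$:
\begin{itemize}
\item[(i)] if one of its flags is toroidal, then both are;
\item[(ii)] at least one of its flags is descending.
\end{itemize}

Cover $\cX$ by finitely many affine open sets, and choose finitely many nonzero generators of their coordinate rings over $\fo$. By Lemma~\ref{lemm:mono}(2), we may assume that at each edge $e$, each generator or its inverse is regular. A valuation ring of $F$ dominating $\cO_{\cU,e}$ contains one of these coordinate rings, since $\cX$ is proper. That ring is then contained in $\cO_{\cU,e}$. So $\cU\dra\cX$ is defined at $e$, and the image $x$ of $e$ is the center of both flags. The equations $x_i$ of Definition~\ref{defi:desc} divide $t$, hence are units times monomials in $y_1,y_2$. Now \eqref{eqn:opp} gives (i).

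Next, write $y_1=f/f'$ with $f,f'\in\cO_{\cX,x}$, and apply Lemma~\ref{lemm:mono}(2) to $f$ and $f'$. Every resulting edge $e'$ over $e$ maps to $x$, so it satisfies (i). At $e'$, the exponent vectors of $y_1$ and $t$ are not proportional, so $y_1$ has nonzero slopes. The same is then true of $f$ or of $f'$. Both are units times monomials at $e'$, and \eqref{eqn:opp} gives (ii).

\medskip
\noindent\emph{Step 3. Counting.}

Let $e$ be an edge of $\cU$ of type $\beta$. Since $\beta$ is not $\bA^2$-divisible, $\kappa(e)$ is not ruled. If the flags of $e$ are toroidal, give each of them weight $1/2$. Otherwise, give weight $1$ to one descending flag of $e$. The total weight is $e_\beta(\cU)$. Distinct edges through a vertex give distinct flags, because $\cU$ is separated.

By Lemma~\ref{lemm:key}(b), the flags at a vertex of $\cU$ which is not a vertex of $\cX$ have total weight at most $1$, and total weight $0$ unless the vertex has type $\beta$. By Step 1, there are $v_\beta(\cU)-v_\beta(\cX)$ such vertices of type $\beta$.

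By Lemma~\ref{lemm:key}(a), a weighted flag at a vertex of $\cX$ has weight $1/2$, and is one of the $2e_\beta(\cX)$ flags given by edges of $\cX$ of type $\beta$. Thus
$$
e_\beta(\cU)\le v_\beta(\cU)-v_\beta(\cX)+e_\beta(\cX),
$$
that is, $\chi_\beta(\cX)\le\chi_\beta(\cU)=\chi_\beta(\cX')$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:main}(1)]
Over $\fo=\cO_{B,b}$, the two families are proper snc models of one function field, each with a single vertex and no edges. Theorem~\ref{theo:rho} gives $[\cX_b]\equiv[\cX'_b]$ modulo $\bL^2$. So either the fibers are birational, or both are $\bA^2$-divisible.
\end{proof}

Since $\cX'$ need not be proper in Proposition~\ref{prop:ineq}, we also obtain an analogue of Matsusaka's theorem on specialization of ruledness \cite[Section IV.1]{Ko96}.

\begin{coro}
Let $\pi:\cX\ra B$ be smooth and proper over a connected Dedekind scheme, with geometrically connected fibers. If the generic fiber is $\bA^2$-divisible, so is every closed fiber.
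\end{coro}

\begin{proof}
We may replace $B$ by $\Spec(\fo)$ with $\fo$ complete, hence excellent. Write $F=F_0(y_1,y_2)$, and let $V$ be the vertex of $\cX$. The residue field of $V_0=V\cap F_0$ has transcendence degree $n-2$ over $k$. Lift a transcendence basis to $u_1,\ldots,u_{n-2}\in V_0$. Then $V_0$ is a localization of the normalization of $\fo[u_1,\ldots,u_{n-2}]$ in $F_0$. Shrinking, we get an snc model $\mathcal Y$ of $F_0$ whose only vertex is $V_0$, and $V$ has a center on $\mathcal Y\times\bP^2$. If $\beta=[\kappa(V)]$ were not $\bA^2$-divisible, we would have $1=\chi_\beta(\cX)\le\chi_\beta(\mathcal Y\times\bP^2)=0$.
\end{proof}

\begin{exam}
Let $k$ be algebraically closed, and let $\beta$ be the type of a nonrational, separably unirational fourfold. By the Castelnuovo--Zariski criterion, $\beta$ is not $\bA^2$-divisible. Hence every proper snc model of a rational fourfold has as many vertices as edges of type $\beta$. This is the degeneration obstruction of \cite{KT}, \cite{NO} for such types, now in every characteristic.
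\end{exam}

\section{Threefolds and fourfolds}
\label{sect:four}

It remains to treat fibers birational to $S\times\bP^2$ with $\dim(S)\le2$. For these, an invariant coarser than the birational type suffices.

For a proper $k$-scheme $W$ and a field $L/k$, \emph{$R$-equivalence} on $W(L)$ is generated by identifying the images of $0$ and $\infty$ under morphisms $\bP^1_L\ra W$. Let $\cB$ be the localization of the category of smooth $k$-varieties with respect to birational morphisms. Kahn and Sujatha \cite[Theorem 6.6.3]{KS} proved that, over any field, for smooth $U$ and smooth proper $W$, passing from a rational map to its class in $\cB$ gives a bijection
\begin{equation}
\label{eqn:KS}
W(k(U))/R\simeq\Hom_{\cB}(U,W).
\end{equation}
In particular, $W\times\bP^r\ra W$ is an isomorphism in $\cB$.

We first check that isomorphism classes in $\cB$ specialize. This is a variant of known arguments on specialization of $R$-equivalence \cite{Ko04}, \cite{AM}, \cite{KS}; we include a proof that covers mixed characteristic.

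Let $O$ be a regular local ring with fraction field $F$ and residue field $\kappa$, let $Z$ be a proper $O$-scheme, and let $P\in Z(F)$. An ordered regular system of parameters $\mathbf x=(x_1,\ldots,x_d)$ determines a point $P_{\mathbf x}\in Z(\kappa)$, by successive reduction along the discrete valuation rings $(O/(x_1,\ldots,x_{i-1}))_{(x_i)}$.

\begin{lemm}
\label{lemm:R}
The $R$-equivalence class of $P_{\mathbf x}$ does not depend on $\mathbf x$. If $V$ is a prime divisor of $O$, the reduction of $P$ along $V$ is $R$-equivalent to $P_{\mathbf x}$ in $Z(\kappa(V))$.
\end{lemm}

\begin{proof}
Let $C$ be a reduced closed subscheme of dimension $\le1$ of a regular surface, proper over a field, such that all rational points of $C$ are $R$-equivalent in $C$. After blowing up a closed point, the reduced preimage of $C$ has the same property. Indeed, nonconstant maps $\bP^1\ra C$ lift, and the fiber over a rational point is a point or a projective line.

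Rational maps from a regular surface to a proper scheme are resolved by blowups of closed points. Applying the above to the closed fiber of $\bP^1$ over a discrete valuation ring, we see that reduction preserves $R$-equivalence. Applying it to the closed point of $\Spec(O)$, we get the first claim for $d=2$.

For $d>2$, the class of $P_{\mathbf x}$ depends only on $x_1$, by induction. It does not change when $x_1$ and $x_2$ are exchanged, by the two-dimensional case for $O_{(x_1,x_2)}$. Given two regular parameters, there is a third which is linearly independent from each of them in $\fm/\fm^2$. This proves the first claim.

For the second, by Theorem~\ref{theo:ZA}, it suffices to show that the class attached to a quadratic transform of $O$, at a point $z$ of the exceptional divisor $E=\bP^{d-1}_\kappa$, is the image of the class attached to $O$. A point of $Z$ over a field $L(y)$ is $R$-equivalent, over $L(y)$, to its value at $y=0$. Hence the reduction of $P$ along $E$ is $R$-equivalent to a constant point $Q\in Z(\kappa)$. Using parameters that begin with an equation of $E$, we see that the class attached to any $z\in E$ is that of $Q$. At the $\kappa$-point with parameters $(x_1/x_d,\ldots,x_{d-1}/x_d,x_d)$, this class is that of $P_{\mathbf x}$.
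\end{proof}

We will use the following description of composition in $\cB$. Let $f:U\dra W$ and $g:W\dra W'$ be rational maps of smooth varieties, with $W'$ proper, and let $y\in W$ be the image of the generic point of $U$. Then $\kappa(y)\subseteq k(U)$ is separable over $k$. So the subschemes cut out by initial segments of a regular system of parameters $\mathbf x$ at $y$ are smooth near $y$. Restricting $g$ to them one at a time, we find that
\begin{equation}
\label{eqn:comp}
[g]\circ[f]\ \text{ is represented by }\ g_{\mathbf x}\in W'(\kappa(y))\subseteq W'(k(U)).
\end{equation}

\begin{prop}
\label{prop:B}
In the setting of Theorem~\ref{theo:main}, for any $n$ and $k$, the fibers $\cX_b$ and $\cX'_b$ are isomorphic in $\cB$.
\end{prop}

\begin{proof}
By properness, the birational map and its inverse restrict to rational maps $f:\cX_b\dra\cX'_b$ and $g:\cX'_b\dra\cX_b$, not necessarily dominant. Let $\eta$ be the generic point of $\cX_b$, and put $O=\cO_{\cX',f(\eta)}$. If $\dim(O)=1$, then $f$ is birational. Otherwise, $V=\cO_{\cX,\eta}$ is a prime divisor of $O$.

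Apply Lemma~\ref{lemm:R} to $Z=\cX\times_B\Spec(O)$, the generic point $P$ of $\cX$, and parameters beginning with a uniformizer at $b$. By \eqref{eqn:comp}, $P_{\mathbf x}$ represents $[g]\circ[f]$. The reduction of $P$ along $V$ is $\eta$, so $[g]\circ[f]$ is the identity. By symmetry, so is $[f]\circ[g]$.
\end{proof}

\begin{lemm}
\label{lemm:surf}
Let $S$ and $S'$ be smooth, projective, geometrically connected $k$-varieties which are isomorphic in $\cB$. Assume that both are curves, or that $k$ is perfect, both are surfaces, and $S$ is not geometrically rational. Then $S$ and $S'$ are birational over $k$.
\end{lemm}

\begin{proof}
By \eqref{eqn:KS}, the isomorphism and its inverse are represented by rational maps $f:S\dra S'$ and $g:S'\dra S$. Let $\eta$ be the generic point of $S$.

Suppose first that $S$ is a curve of positive genus, or a surface that is not geometrically ruled. Then $\eta$ is the only point in its $R$-equivalence class in $S(k(S))$. Indeed, otherwise there is a rational map $S\times\bP^1\dra S$ which is the identity on $S\times0$ and is not constant on a general $\bP^1$. It is dominant and separable, so $S_{\bar k}$ carries free rational curves and its plurigenera vanish \cite[Section IV.1]{Ko96}. This contradicts the classification of curves and surfaces, valid in all characteristics \cite{Ba}. Now \eqref{eqn:comp} shows that $\eta$ is defined over $\kappa(f(\eta))$. Thus $\kappa(f(\eta))=k(S)$, and $f$ is birational. The same argument applies with $S$ and $S'$ exchanged.

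In the remaining case for curves, $S$ and $S'$ are conics, each with a point over the function field of the other. Such conics are isomorphic, since the kernel of $\Br(k)\ra\Br(k(S))$ is generated by the class of $S$.

In the remaining case for surfaces, both are geometrically ruled. The Albanese map of $S$ gives a morphism $p:S\ra C$ onto a smooth curve of positive genus, whose generic fiber is a smooth conic. Morphisms in $\cB$ to a curve of positive genus are simply rational maps. Since $[p\circ g]\circ[f]=[p]$, the map $p\circ g$ is not constant. So $S'$ is not geometrically rational, and has a similar fibration $p':S'\ra C'$. Every map from $S$, respectively $S'$, to a curve of positive genus factors uniquely through $p$, respectively $p'$. It follows that $f$ and $g$ cover mutually inverse isomorphisms between $C$ and $C'$. Each of the two generic conics then has a point over the function field of the other, so they are isomorphic.
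\end{proof}

\begin{proof}[End of the proof of Theorem~\ref{theo:main}]
By Section~\ref{sect:spec}, we may assume that the two fibers are birational to $S\times\bP^2$ and $S'\times\bP^2$, with $S,S'$ geometrically integral of dimension $n-2$. This settles $n\le2$. If $S$ and $S'$ can be chosen smooth and projective, then they are isomorphic in $\cB$, by Proposition~\ref{prop:B}.

Let $n=3$, and take $S,S'$ regular and projective. We check that $S$ is smooth even if $k$ is imperfect. Let $\tilde S$ be the normalization of $S_{\bar k}$. If $\tilde S$ has positive genus, the image of $\cX_b$ in its Albanese torsor is a smooth curve, which becomes $\tilde S$ over $\bar k$. Its function field and $k(S)$ are subfields of $k(\cX_b)$ that coincide over $\bar k$, so they are equal. If $\tilde S\simeq\bP^1$, then $\cX_b$ is geometrically rational. The scheme of very free maps $\bP^1\ra\cX_b$ is smooth, so its points over the separable closure $k_s$ are dense. One of these curves dominates $S_{k_s}$, and $S_{k_s}\simeq\bP^1$ by L\"uroth's theorem. Thus $S$, and likewise $S'$, is smooth. Lemma~\ref{lemm:surf} gives (2).

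Let $n=4$, with $k$ perfect. By resolution of surfaces, we may take $S,S'$ smooth and projective. By Lemma~\ref{lemm:surf}, they are birational unless both are geometrically rational. This gives (3) and (4).

For the last assertion, take $\cX'=\bP^4_B$ and $S'=\bP^2$. It remains to consider a finite field $k$ and a geometrically rational surface $S$ which is isomorphic to $\Spec(k)$ in $\cB$. The generic point of $S$ is then $R$-equivalent to a point $s\in S(k)$. Hence the diagonal is rationally equivalent to $S\times s$ plus a cycle supported on $D\times S$, for some curve $D\subset S$. Letting these correspondences act, we factor the identity of the Galois module $\Pic(S_{\bar k})$ through the permutation module on the components of $D_{\bar k}$. Therefore
$$
\Br(S_{k'})=\mathrm H^1(k',\Pic(S_{\bar k}))=0
$$
for every finite extension $k'/k$. By a theorem of Colliot-Th\'el\`ene \cite{CT}, a smooth projective geometrically rational surface over a finite field with this property is rational.
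\end{proof}

\begin{rema}
Every specialization of points on a Noetherian scheme is induced by a discrete valuation ring. This ring may be enlarged so that its fraction field contains a given finite extension and its residue field is algebraically closed. Hence, for $n\le4$, geometric birational types specialize in smooth proper families with geometrically connected fibers over any Noetherian base.
\end{rema}

\section{Specialization without factorization}
\label{sect:cond}

We return to the notation of Section~\ref{sect:spec}. Weak factorization is known to follow from suitably functorial resolution \cite{AT}. We show that the invariance of the full class $\rho$ needs less.

Let $W$ be a regular scheme with an snc divisor, its boundary. A blowup is \emph{admissible} if its center is regular, irreducible, of codimension $\ge2$, and has normal crossings with the boundary. The new boundary is the preimage of the old one together with the exceptional divisor. Consider the hypothesis:

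\begin{itemize}
\item[$(\mathrm P_d)$] For every regular integral scheme $W$ of dimension $\le d$, proper over $\fo$, with an snc boundary, and every nonzero ideal sheaf $\cI$, there is a finite sequence of admissible blowups after which $\cI$ defines a divisor whose union with the boundary is snc.
\end{itemize}
Here and below, $W$ may lie over $k$.

\begin{theo}
\label{theo:cond}
Assume $(\mathrm P_{n+1})$. Then $\rho(\cX)=\rho(\cX')$ for all proper snc models $\cX,\cX'$ of $F$. In particular, if $(\mathrm P_{n+1})$ holds over $\cO_{B,b}$, the fibers in Theorem~\ref{theo:main} are birational, with no further assumption.
\end{theo}

The proof is a form of Morse theory for the log discrepancy. The use of log discrepancies to contract dual complexes goes back to \cite{dFKX}; see also \cite{MN}.

A \emph{pair} is a regular integral scheme $W$, proper over $\fo$, with an snc boundary $D=\bigcup D_i$ and real numbers $a_i$, where $a_i>0$ if $D_i$ is not contained in the special fiber. Put $\Delta=\sum(1-a_i)D_i$, $I_-=\{i\mid a_i<0\}$, and
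$$
\partial(W,\Delta):=\sum_{\emptyset\ne J\subseteq I_-}(-1)^{\#J-1}\bL^{\#J-1}[D_J].
$$
A birational morphism of pairs $h:W'\ra W$ is \emph{crepant} if $h^{-1}(D)\subseteq D'$ and $\Delta'=h^*\Delta-K_{W'/W}$.

An admissible blowup, with center of codimension $c$ contained in exactly $D_1,\ldots,D_m$, becomes crepant when we attach to the exceptional divisor the number
\begin{equation}
\label{eqn:disc}
a_1+\cdots+a_m+(c-m).
\end{equation}
With Theorem~\ref{theo:ZA}, this shows that for any crepant $h$,
\begin{equation}
\label{eqn:pos}
a'_j>0\quad\text{if }a_i>0\text{ for all }D_i\supseteq h(D'_j).
\end{equation}

A component $Z$ of $D_J$, $J\ne\emptyset$, is a \emph{null stratum} if $a_j=0$ for all $j\in J$. Restricting the other components of $\Delta$ gives a pair $(Z,\Delta_Z)$ over $k$. Define
\begin{equation}
\label{eqn:ind}
\begin{aligned}
\ind(Z)&:=\bL^{\#J-1}\bigl([Z]-\bL\,\partial(Z,\Delta_Z)\bigr)\\
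&\phantom{:}=\bL^{\#J-1}\sum_{J'\subseteq I_-}(-1)^{\#J'}\bL^{\#J'}[Z\cap D_{J'}].
\end{aligned}
\end{equation}

\begin{prop}
\label{prop:crep}
Assume $(\mathrm P_d)$. If $h:W'\ra W$ is a crepant morphism of pairs of dimension $\le d$, then $\partial(W',\Delta')=\partial(W,\Delta)$.
\end{prop}

\begin{proof}
We use induction on the dimension; in dimension $\le1$, $h$ is an isomorphism. Suppose that a crepant morphism is an isomorphism over the generic point of a null stratum $Z$, with strict transform $Z'$. By adjunction, $Z'\ra Z$ is crepant. By induction,
\begin{equation}
\label{eqn:strict}
\ind(Z')=\ind(Z).
\end{equation}

\medskip
\noindent\emph{Step 1. If at most one $a_i$ vanishes on $W$, then every null stratum of $W'$ that is not the strict transform of a component of $D$ has index zero.}

Assume first that $h$ is a sequence of admissible blowups, and use induction on its length. Let $C$ be the last center and $E$ its exceptional divisor, with notation as in \eqref{eqn:disc}. Strata not contained in $E$ are covered by \eqref{eqn:strict}. Let $Z\subseteq E$ be a null stratum; then \eqref{eqn:disc} vanishes. The stratum $Z$ is a projective bundle over a component $Z_0$ of $C\cap D_{J_2}$, where $J_2$ is disjoint from $\{1,\ldots,m\}$. Its fibers are cut out in those of $E$ by coordinate hyperplanes indexed by a set $J_1\subseteq\{1,\ldots,m\}$. Here $a_j=0$ on $J_1\cup J_2$. Let $J_-=\{i\le m\mid a_i<0\}$.

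If $J_-\ne\emptyset$, some term of \eqref{eqn:disc} is positive, so $\#J_1+\#J_-<c$. Intersecting $Z$ with any of the hyperplanes indexed by $J_-$ therefore leaves a nonempty projective bundle, over $Z_0$ and over each of its strata. So the class $\bL^{\#J'}[Z\cap D_{J'}]$ in \eqref{eqn:ind} does not depend on $J'\cap J_-$, and the alternating sum vanishes.

If $J_-=\emptyset$, then $c=m$ and $a_1=\cdots=a_m=0$. Thus $Z_0$ is a null stratum of codimension $\ge2$. The components of the boundary of $Z$ with $a_i<0$ are pulled back from $Z_0$, and $\ind(Z)=\ind(Z_0)$. This is zero by induction on the length.

Now let $h$ be arbitrary, and let $Z'$ be a null stratum of $W'$ as in the statement. If $\codim(Z')\ge2$, blow it up; by the last computation, the exceptional divisor has the same index. So we may assume that $Z'$ is a divisor, exceptional over $W$. The blowup of some ideal on $W$ dominates $W'$. Multiply this ideal by the ideal of $h(D')$ and apply $(\mathrm P_d)$. We get a sequence of admissible blowups $W''\ra W$ which factors through $W'$. Add the zero divisor of the ideal to the boundary of $W''$, with $a_i=1$ on the new components. This changes no index and makes $W''\ra W'$ crepant. The claim follows from \eqref{eqn:strict} and the admissible case.

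\medskip
\noindent\emph{Step 2. Moving the coefficients.}

Choose $H=\sum c_iD_i$, with $c_i>0$ if $D_i$ lies in the special fiber and $c_i=0$ otherwise, such that the ratios $a_i/c_i$, $i\in I_-$, are distinct. For $s\ge0$, the morphism $h$ is crepant for
$$
\Delta_s=\Delta-sH,\qquad\Delta'_s=\Delta'-s\,h^*H.
$$
The attached numbers are nondecreasing in $s$. Hence $\partial(W,\Delta_s)$ and $\partial(W',\Delta'_s)$ are right-continuous step functions, with finitely many jumps. By \eqref{eqn:pos}, both vanish for $s\gg0$, and every number that vanishes at some $s$ is strictly increasing. Sorting the subsets $J$ by their null part, we find that for $s>0$ and small $\epsilon>0$,
$$
\partial(W',\Delta'_{s-\epsilon})-\partial(W',\Delta'_s)=\sum_Z(-1)^{\codim(Z)-1}\,\ind(Z),
$$
where $Z$ runs over the null strata of $(W',\Delta'_s)$. The same formula holds on $W$, where at most one of the numbers $a_i+sc_i$ vanishes. By Step 1 and \eqref{eqn:strict}, the two functions have the same jumps. So they agree at $s=0$.
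\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:cond}]
Choose a nonzero ideal on $\cX$ whose blowup dominates $\cX'$, and such that $\cX\dra\cX'$ is an open immersion outside its zero locus. By $(\mathrm P_{n+1})$, we get a proper snc model $W$ dominating $\cX$ and $\cX'$, with an snc boundary that contains the special fiber and the exceptional divisors of both morphisms.

On $\cX$, take $\Delta=N\cdot\mathrm{div}(t)$, and let $\Delta'$ be its crepant pullback to $W$. For $N\gg0$, on both models, the components with $a_i<0$ are exactly those of the special fiber. Proposition~\ref{prop:crep} gives
$$
\rho(\cX)=\partial(\cX,\Delta)=\partial(W,\Delta')=\rho(W).
$$
In the same way, $\rho(\cX')=\rho(W)$.
\end{proof}

\begin{rema}
For excellent $\fo$ of residue characteristic zero, $(\mathrm P_d)$ is Hironaka's theorem. So Theorem~\ref{theo:cond} also gives a proof of the main theorem of \cite{KT} that avoids weak factorization.
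\end{rema}

\end{document}
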